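\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{thmmain}{Main Theorem}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\Ram}{\mathrm{Ram}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
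\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\hL}{\widehat\Lambda}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}
\title{The commensurability classes of unstable fake quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An irreducible fake quadric is unstable if its fundamental group interchanges the two factors of the bidisk. Linowitz, Stover and Voight gave a finite list of commensurability classes in which such a surface might occur. We prove that exactly $22$ classes do occur, fifteen over real quadratic fields and seven over quartic fields. No assumption is made on the field or on the level of the lattice.
\end{abstract}

\maketitle

\subsection*{Introduction}

Let $\cH=\mathbf H^2\times\mathbf H^2$, and let $\Isom^h(\cH)$ be its group of holomorphic isometries. An \emph{irreducible fake quadric} is a quotient $\Gamma\backslash\cH$ by a torsion-free, cocompact, irreducible lattice $\Gamma\le\Isom^h(\cH)$ of covolume $16\pi^2$. Such a surface is of general type and has the rational cohomology of $\PP^1\times\PP^1$. The elements of $\Gamma$ that preserve each factor form the \emph{stable subgroup} $\Gamma_{st}$. We call $\Gamma$ and the surface \emph{unstable} if $\Gamma\ne\Gamma_{st}$. These are the irreducible analogues of the surfaces of mixed type of Bauer--Catanese--Grunewald \cite{BCG}.

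Linowitz--Stover--Voight \cite{LSV} proved that $\Gamma$ lies in one of an explicit finite list of maximal arithmetic lattices. Much of their effort goes into allowing $\Gamma$ to be unstable, which doubles the volume bound. Their condition is only necessary, and they do not decide for any entry whether it contains an unstable fake quadric. We decide this for every entry.

The commensurability class of $\Gamma$, which we always take up to conjugacy, corresponds to a quaternion algebra $B$ over a totally real field $k$, up to ring isomorphism. If $\Gamma$ is unstable, then $k$ is a quadratic extension of a field $F$, and the real places that split $B$ are the two places above one real place of $F$. Let $d$ be the discriminant of $k$ and $D$ the norm of the discriminant of $B$.

\begin{thmmain}
Exactly $22$ commensurability classes contain the fundamental group of an unstable irreducible fake quadric. Fifteen are defined over real quadratic fields, one for each of the following pairs $(d,D)$:
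\[
\begin{array}{c|c|c|c|c|c|c|c}
d&5&8&12&21&24&28&60\\ \hline
D&20,\,36&18&6,\,50,\,75,\,98&12,\,21&6,\,150&14,\,126&6,\,15
\end{array}
\]
The other seven are all the classes with the following data:
\[
\begin{array}{c|c|c|c|c}
k&F&d&D&\text{number of classes}\\ \hline
\Q(\sqrt2,\sqrt3)&\Q(\sqrt2)&2304&18&1\\
\Q(\sqrt3,\sqrt7)&\Q(\sqrt7)&7056&12&2\\
\Q\bigl(\sqrt{(5+\sqrt{17})/2}\,\bigr)&\Q(\sqrt{17})&9248&4&2\\
\Q\bigl(\sqrt{6+\sqrt{33}}\,\bigr)&\Q(\sqrt{33})&13068&6&2
\end{array}
\]
\end{thmmain}

None of these algebras descends to $F$. Hence an unstable irreducible fake quadric contains no totally geodesic complex curve (Corollary \ref{cor:geod}).

The proof runs as follows. To an element $\gamma$ that interchanges the factors we attach a class $\delta(\gamma)\in F^\times/F^{\times2}$. It refines the reduced norm of $\gamma^2$ and is almost determined by the ramification of $B$. Combined with the structure of the local automorphism groups of $B$, it gives a torsion-free lattice in each of the $22$ classes. To eliminate the other classes we must control \emph{all} subgroups of index up to $120$ in a maximal lattice. For this we need to know that they are congruence subgroups. This is a case of Serre's conjecture for which we know no published proof, so we include one. The existence of torsion then becomes a local question.

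The eliminations start from the computer enumeration in \cite{LSV}; we use no further machine computation. We do not count the isomorphism classes of surfaces within each commensurability class, and we do not classify stable fake quadrics.

\subsection*{Relation with previous work}

Stable examples were constructed by Kuga and Shavel \cite{Shavel} and by D\v zambi\'c \cite{Dz}. Involutions that interchange the factors were studied by Granath \cite{Gr} and D\v zambi\'c--Roulleau \cite{DR}. Mendel--Vdovina \cite{MV} recently obtained $p$-adically uniformized fake quadrics from semilinear $S$-arithmetic groups. Their surfaces lie in the classes $(24,150)$ and $(28,126)$, and we claim no priority for existence in these two classes.

Our local criterion for torsion is a variant of the embedding theorem of Chinburg--Friedman \cite{CF}. The invariant $\delta$ is a form of the multiplier of an improper similitude; compare \cite[\S13]{KMRT}. The proof of the congruence property follows Ihara's idea \cite{Ih} of comparing covers on the special fibre of a Hecke correspondence. It also uses the Goren--Oort divisors \cite{TX} and the principle that disjoint divisors give rise to pencils (compare \cite{To}), and it ends with a theorem of Prasad--Rapinchuk \cite{PR}.

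\subsection*{Contents}

Section \ref{sec:back} fixes notation and recalls the result of \cite{LSV}. Section \ref{sec:csp} proves the congruence property. Section \ref{sec:tors} introduces $\delta$ and develops the local tools. The $22$ classes are realized in \S\ref{sec:exist} and the others are eliminated in \S\ref{sec:elim}. The Appendix lists the candidates.

\section{Background}\label{sec:back}

\subsection*{Lattices from quaternion algebras}

References for this material are \cite{Borel,Dz,LSV,MR}. Let $k$ be totally real of degree $n$, and let $B$ be a quaternion division algebra over $k$ that is split at exactly two real places $v_1,v_2$. Write $\Ram$ for the set of \emph{finite} primes ramified in $B$. The class of $B$ contains an unstable lattice only if an involution $\tau$ of $k$ interchanges $v_1$ and $v_2$ and preserves $\Ram$. Outside \S\ref{sec:csp} we assume this, and we put $F=k^\tau$.

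The group $\cA=\Aut_F(B)$ acts on $\cH$ and is the commensurator of the class. An element of $\cA$ that induces $\tau$ on $k$ is a \emph{swap}. Let $\cG\le\cA$ be the subgroup of holomorphic elements. It contains swaps, and $\cG_{st}=B^+/k^\times$, where $B^+$ is the group of elements of totally positive reduced norm. The elements that are holomorphic or antiholomorphic form a subgroup $\cA^\pm$ of index two in $\cA$. A swap lies in $\cA^\pm$ exactly when its square is holomorphic.

Let $\cE$ be an Eichler order of squarefree level. Let $S$ be the set of primes dividing the level and $N$ the norm of the level. Let $\Lambda$ be the stabilizer of $\cE$ in $\cG$, and put $\Lambda^1=\cE^1/\{\pm1\}$. The reduced norm identifies $\Lambda_{st}/\Lambda^1$ with the group $V\le k^\times/k^{\times2}$ of totally positive classes that have even valuation outside $\Ram\cup S$. We write $a\sim b$ if $a/b\in k^{\times2}$. Let $\chi$ denote covolume divided by $16\pi^2$. Then
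\begin{equation}\label{eq:vol}
\chi(\Lambda^1)=2^{1-n}|\zeta_k(-1)|\prod_{v\in\Ram}(\N v-1)\prod_{v\in S}(\N v+1),\qquad \chi(\Lambda_{st})=\frac{\chi(\Lambda^1)}{|V|}.
\end{equation}

If $S=\emptyset$, then $|V|=2^{\#\Ram}\,t$, where $t$ is the order of the narrow class group modulo squares and the primes of $\Ram$. This $t$ is also the number of $B^+$-conjugacy classes of maximal orders.

\begin{lemma}\label{lem:type}
Let $S=\emptyset$.
\begin{enumerate}
\item[(a)] If $|V|=2^{\#\Ram}$, then $\Lambda$ contains a swap.
\item[(b)] Suppose that $\Ram=\emptyset$, that $|V|=2$, and that $k$ has a totally imaginary quadratic extension unramified at all finite primes. Then any two Eichler orders of the same level are conjugate under $B^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) we have $t=1$, so any swap in $\cG$ can be corrected by an element of $B^+$. In (b), the given extension is the only quadratic extension unramified at the finite primes, and it ramifies at $v_1$. Thus the type number is one.
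\end{proof}

\subsection*{The candidates}

An unstable fake quadric group is a torsion-free lattice $\Gamma\le\cG$ that contains a swap and has $\chi(\Gamma_{st})=2$. It has bounded orbits on the Bruhat--Tits trees of $B$, so it lies in some $\Lambda$ with $\tau(S)=S$. Its index there is
\[
I=2/\chi(\Lambda_{st}).
\]

\begin{theorem}[Linowitz--Stover--Voight]\label{thm:LSV}
Every unstable irreducible fake quadric group lies in a group $\Lambda$ whose data $(d,D,N)$ occur in an unstarred row of the Appendix of \cite{LSV}.
\end{theorem}

In terms of the columns of that table, $I=32\pi^2/(\mathrm{vol}\cdot\mathrm{hol})$. Our Appendix lists the unstarred rows for which $I$ is an integer. We refer to rows by $(d,D)$ or $(d,D,N)$.

\section{Subgroups of finite index}\label{sec:csp}

\begin{theorem}\label{thm:csp}
Every subgroup of finite index in $\cE^1$ contains a principal congruence subgroup.
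\end{theorem}

We will deduce this from the following result of \cite{PR}; see also \cite{Ra}. It assumes the Margulis--Platonov conjecture, which is known for $B^1$ \cite[Ch.~9]{PlR}.

\begin{theorem}[Prasad--Rapinchuk]\label{thm:PR}
Let $\Sigma$ be a set of finite primes of $k$, disjoint from $\Ram$. Suppose that $\Sigma$ contains all but finitely many of the primes with a prescribed Frobenius class in some finite Galois extension of $k$. Then every $\Sigma$-arithmetic subgroup of $B^1$ is a congruence subgroup.
\end{theorem}

\subsection*{An integral model}

Choose an imaginary quadratic field $K_0$ in which the primes dividing $D$ split, and put $K=kK_0$ and $B_K=B\otimes_kK$. There is a PEL datum on a free $B_K$-module of rank one whose derived group is $B^1$. Its signature is $(1,1)$ at $v_1,v_2$ and definite at the other real places $v_3,\dots,v_n$ \cite[\S6]{De}, \cite[\S3]{TX}. Fix a neat level that is a product of local groups. One component of the complex moduli space is then $\Delta\backslash\cH$, where $\Delta$ is a congruence subgroup of $B^1$. Indeed, an element of the arithmetic group has multiplier one, so its reduced norm is a root of unity, which is trivial by neatness. We can make $\Delta$ as small as we wish.

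Let $M$ be the Galois closure of $K$ over $\Q$. Let $p$ be a prime that splits completely in $M$ and at which the datum and the level are unramified, and let $\p\mid p$ be a prime of $k$. Put $\F=\overline\F_p$. Identify $\C$ with an algebraic closure of $W(\F)[1/p]$ in such a way that $v_1$ induces $\p$. The moduli scheme $\cM$ over $W(\F)$ is smooth and quasi-projective \cite[\S5]{Ko}. It is also proper. Indeed, the characters of the toric part of a degeneration would span a nonzero $B_K$-module. If $\Ram\ne\emptyset$, then $B_K$ is a division algebra and such a module is too large. Otherwise there is a definite place, and the signature condition fails there.

The $p$-divisible group of the universal abelian scheme $A$ is the product of $\prod_{i=1}^nG_i^2$ and its dual, where $G_i$ has height two and belongs to $v_i$. The groups $G_1,G_2$ have dimension one, and the others are \'etale or multiplicative. For a finite flat subgroup $C\subset G_1$, let $A_C$ be the point of $\cM$ obtained by the quasi-isogeny that replaces $G_1$ by $G_1/C$ and changes the dual factor dually.

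On the special fibre $\overline\cM$, taking for $C$ the kernel of Frobenius defines the partial Frobenius $\Fr_1\colon\overline\cM\to\overline\cM$. It replaces $G_1$ by $G_1^{(p)}$ and is bijective on geometric points. For $i=1,2$, let $\omega_i$ be the Hodge line bundle of $G_i$. Then $\Fr_1^*\omega_2\cong\omega_2$. The determinant of the Hodge bundle of $A$ is numerically $4(\omega_1+\omega_2)$, so $\omega_1+\omega_2$ is ample. Let $Z$ be the zero scheme of the Hasse invariant of $G_1$, a section of $\omega_1^{p-1}$. We will use the following fact.
\begin{quote}
$(*)$ If $G_i$ is everywhere ordinary or everywhere supersingular along a complete curve, then $\omega_i$ has degree zero on that curve.
\end{quote}
In the first case the Hasse invariant trivializes $\omega_i^{p-1}$. In the second, Frobenius and Verschiebung on the Dieudonn\'e bundle give $\omega_i\cong\omega_i^{p^2}$ on the normalization.

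\begin{lemma}\label{lem:curve}
Every complete curve in $\overline\cM$ meets $Z$.
\end{lemma}

\begin{proof}
Let $Y$ be an irreducible complete curve that misses $Z$. The curves $\Fr_1^m(Y)$ also miss $Z$. So they have $\omega_1$-degree zero and positive $\omega_2$-degree at most $\omega_2\cdot Y$. They are all defined over one finite field, so they are finite in number. Hence $\Fr_1^m(Y)=Y$ for some $m>0$. This map preserves $\omega_2$, so it has degree one on $Y$. It therefore induces an automorphism of the normalization $\widetilde Y$. That automorphism is defined over a finite field, so after increasing $m$ it is the identity.

We obtain a $B_K$-linear self-quasi-isogeny $f$ of $A_{\widetilde Y}$ that preserves the polarization up to a scalar. On $G_1$ it is the $m$-fold Frobenius followed by an isomorphism. The algebra $L=K[f]$ is stable under the Rosati involution, so it is a product of fields. It commutes with $B_K$ on the rational Tate module, which has rank one, so $[L:K]\le2$. Equality holds because $f$ is not a scalar on the ordinary group $G_1$.

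Completing $L$ at the place of $K$ that belongs to $G_2$ gives a quadratic \'etale $\Q_p$-algebra. It embeds in $\End(G_{2,y})\otimes\Q$ for every $y\in\widetilde Y(\F)$. If it is split, no $G_{2,y}$ is supersingular. If it is a field, no $G_{2,y}$ is ordinary. By $(*)$ we get $\omega_2\cdot Y=0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:conn}
In every connected finite \'etale cover $Y$ of a component of $\overline\cM$, the preimage of $Z$ is nonempty and connected.
\end{lemma}

\begin{proof}
It is nonempty by Lemma \ref{lem:curve}. Suppose that it is a sum $Z'+Z''$ of disjoint nonzero effective divisors. Its class is $(p-1)\omega_1$, so $(*)$ gives $Z'^2=Z''^2=0$. By the Hodge index theorem, $aZ'-bZ''$ is numerically trivial for some $a,b>0$. Over $\F$ such a class is torsion. So there is a morphism $Y\to\PP^1$ with two fibres supported on $Z'$ and $Z''$. A third fibre contradicts Lemma \ref{lem:curve}.
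\end{proof}

\subsection*{Extending finite quotients}

For a set $\Sigma$ of primes, let $\Delta_\Sigma\le B^1$ be defined by the same local conditions as $\Delta$ outside $\Sigma$, with no condition at $\Sigma$.

\begin{proposition}\label{prop:ext}
If $Q$ is a finite group of order prime to $p$, then every homomorphism $\varphi\colon\Delta\to Q$ extends to $\Delta_\p$.
\end{proposition}

\begin{proof}
Let $\cM_0$ be the proper scheme of pairs $(A,C)$ with $C\subset G_1[p]$ of order $p$. It has two maps to $\cM$, namely $\alpha(A,C)=A$ and $\beta(A,C)=A_C$. By \cite[X.3.9]{SGA}, the $Q$-torsor defined by $\varphi$ extends over its component of $\cM$. Taking the trivial torsor on the other components gives a torsor $\cT$ on $\cM$. We claim that $\alpha^*\cT\cong\beta^*\cT'$ for some torsor $\cT'$ on $\cM$. By \cite[X.2.1]{SGA} it suffices to prove this on reduced special fibres.

The reduced special fibre of $\cM_0$ is the union of two closed copies of $\overline\cM$:
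\[
Y_1=\{(A,\ker\mathrm{Frob})\},\qquad Y_2=\{(\Fr_1A,\ker\mathrm{Ver})\}.
\]
The maps $\alpha|_{Y_1}$ and $\beta|_{Y_2}$ are isomorphisms, and $\alpha(Y_1\cap Y_2)=Z$ as sets. Choose $\cT'$ so that the two pullbacks agree on $Y_2$. The finite \'etale scheme of isomorphisms between them then has a section over $Y_2$, and hence over $Y_1\cap Y_2$. By Lemma \ref{lem:conn}, the components over $Y_1$ that meet this section have degree one. So the section extends over $Y_1$, which proves the claim.

By strong approximation, $\Delta_\p=\Delta*_{\Delta_0}\Delta'$, where $\Delta$, $\Delta'$ and $\Delta_0$ are the stabilizers of two adjacent vertices and of the edge between them in the tree at $\p$ \cite[II.1.4]{Se}. Over $\C$, the surface $\Delta_0\backslash\cH$ is a component of $\cM_0$, and $\alpha,\beta$ are its projections to $\Delta\backslash\cH$ and $\Delta'\backslash\cH$. By the claim, $\varphi|_{\Delta_0}$ extends to $\Delta'$. Hence $\varphi$ extends to the amalgam.
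\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:csp}]
Let $\varphi\colon\Delta\to Q$ be a finite quotient. After shrinking $\Delta$ and $Q$, we may assume that every congruence subgroup of $\Delta$ maps onto $Q$. We must show that $Q=1$.

Let $\Sigma$ be the set of primes to which Proposition \ref{prop:ext} applies. Choose a prime $\ell\equiv1\pmod{n!}$ that is unramified in $M$. A prime of $k$ whose norm is a primitive root modulo $\ell$ has degree one. So almost all such primes that split completely in $M$ belong to $\Sigma$, and Theorem \ref{thm:PR} applies to $\Sigma$. It remains to extend $\varphi$ to $\Delta_\Sigma$.

The groups $\Delta_\p$ with $\p\in\Sigma$ generate $\Delta_\Sigma$, and $\varphi$ extends to each of them. So the intersections of $\ker\varphi$ with congruence subgroups define a group topology on $\Delta_\Sigma$. The completion is an extension by $Q$ of the closure $\overline\Delta_\Sigma$ of $\Delta_\Sigma$ in the finite adelic points of $B^1$. Inside it, the extension of $\varphi$ identifies the closure of $\Delta_\p$ with $Q\times\overline\Delta_\p$. We thus have compatible lifts of $\overline\Delta$ and of each $B^1_\p$ with $\p\in\Sigma$, all of which centralize $Q$. The lifts at two different primes commute, because their commutator is bimultiplicative with values in the centre of $Q$ and $\SL_2(k_\p)$ is perfect. So the completion is $Q\times\overline\Delta_\Sigma$, and the projection to $Q$ extends $\varphi$.
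\end{proof}

\section{Swaps and torsion}\label{sec:tors}

\subsection*{The invariant of a swap}

Let $\gamma$ be a swap and write $\gamma^2=\Int(b)$. By Hilbert's Theorem 90 we can rescale $b$ so that $\gamma(b)=b$. Then $\trd b$ and $\nrd b$ lie in $F$, and we put
\[
\delta(\gamma)=\nrd b\in F^\times/F^{\times2}.
\]
The same definition applies over each completion of $F$. If $\gamma\in\cG$, then $\delta(\gamma)$ is totally positive.

\begin{lemma}\label{lem:delta}
Let $\gamma$ be a swap and let $\q$ be a prime of $F$.
\begin{enumerate}
\item[(a)] For $g\in B^\times$ we have $\delta(\Int(g)\gamma)=\N_{k/F}(\nrd g)\,\delta(\gamma)$.
\item[(b)] The class $\delta(\gamma)$ fails to be a local norm from $k$ at $\q$ exactly when $\q$ lies below a $\tau$-fixed prime of $\Ram$. In that case no local swap at $\q$ is an involution.
\item[(c)] If $\gamma\in\Lambda$ and $\q$ lies below no prime of $\Ram\cup S$, then $\delta(\gamma)$ has even valuation at $\q$.
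\item[(d)] Suppose that $\q$ ramifies in $k$ and that $B$ is split above $\q$. Then $\gamma$ preserves the two types of vertices of the tree if and only if $\delta(\gamma)$ has even valuation at $\q$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), replace $b$ by $g\gamma(g)b$. If $B$ is split above $\q$, then locally $\gamma=\Int(g)\tau$ with $\tau$ acting on matrix entries, and $\delta(\gamma)=\N(\det g)$. This gives (c), (d), and (b) for such $\q$. If $\q$ splits in $k$, every element is a norm.

Now let $\q$ lie below a $\tau$-fixed prime $\p\in\Ram$. A swap of order two would descend $B_\p$ to $F_\q$. This is impossible, because a quadratic extension splits every quaternion algebra over $F_\q$. If $\delta(\gamma)$ were a norm, then by (a) some local swap $\gamma'$ would have $\nrd b=1$. Either $b=-1$ and $\gamma'$ is an involution, or $\Int(1+b)^{-1}\gamma'$ is one.
\end{proof}

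\subsection*{A local test for torsion}

Let $\hL$ be the profinite completion of $\Lambda$. By Theorem \ref{thm:csp}, $\hL^1=\prod_v\cE_v^1/\{\pm1\}$, where $v$ runs over the finite primes. So $\hL_{st}$ consists of the families $(x_v)$, taken modulo $k^\times$, in which $x_v$ normalizes $\cE_v$ and all the $x_v$ have the same totally positive norm $a\in k$. The invariant $\delta$ is constant on cosets of $\Lambda^1$, so it extends to the swaps in $\hL$.

For $\Gamma\le\Lambda$ of finite index, let $\hG$ be its closure. Let $H\le\prod_v\cE_v^1$ be the preimage of $\hG\cap\hL^1$, and put
\[
H_v=H\cap\cE^1_v .
\]
By normality, the indices of $H$ and of $H_v$ divide $[\Lambda:\Gamma]$.

\begin{lemma}\label{lem:lg}
Suppose that $\hG_{st}$ contains a family $(x_v)$ with $\nrd x_v=a$ and $\trd x_v=s$ for all $v$, where $a,s\in k$ and $s^2-4a$ is totally negative. Then $\Gamma$ contains the image of an element of $B$ of norm $a$ and trace $s$.
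\end{lemma}

\begin{proof}
The CM field $L=k[X]/(X^2-sX+a)$ embeds in $B$ locally everywhere, and hence globally. Let $x_0\in B$ be the image of $X$. Then $(x_v)=gx_0g^{-1}$ for a finite idele $g$ of $B$. The totally positive elements of $k$ and the norms from $L$ generate a subgroup of index two in the finite ideles of $k$. The other coset contains any element of $k$ that is negative only at $v_1$, and such an element lies in $\nrd B^\times$. By strong approximation we can therefore write $g=h\beta l$, with $h\in H$, $\beta\in B^\times$ and $l$ a finite idele of $L$. Then $\beta x_0\beta^{-1}=h^{-1}(x_v)h$ lies in $\hG\cap\Lambda=\Gamma$.
\end{proof}

We say that $y\in\hL_{st}$ \emph{has order two at $v$} if its image in $B_v^\times/k_v^\times$ has order two, that is, if $\trd y_v=0$.

\begin{corollary}\label{cor:test}
Let $y\in\hG_{st}$ have norm $a$. If every coset $y_vH_v$ contains an element of trace zero, then $\Gamma$ contains an involution. The condition at $v$ holds if $y$ has order two at $v$. It also holds if $H_v=\cE_v^1$ and either $v\notin\Ram\cup S$, or $v\in\Ram$ and $-a$ is not a square at $v$. \qed
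\end{corollary}

A \emph{$2$-element} of $\hL$ is one that topologically generates a pro-$2$ group. Since $\hL/\hL^1$ is a $2$-group, every coset of $\hL^1$ that meets $\hG$ contains a $2$-element of $\hG$. If $\tau v=v$, the Frattini argument lets us choose this element to normalize a given Sylow subgroup of $H_v$. We use this without further comment.

\begin{lemma}\label{lem:tame}
Let $v$ be an odd prime. Let $y\in\hL_{st}$ be a $2$-element of norm $a$, and let $\gamma\in\hL$ be a swap that is a $2$-element.
\begin{enumerate}
\item[(a)] If $a$ has odd valuation at $v$, then $y$ has order two at $v$. If $\tau v=v$ and $\delta(\gamma)$ has odd valuation at the prime of $F$ below $v$, then $\gamma^2$ has order two at $v$.
\item[(b)] Let $v\in\Ram$ and $\N v\equiv1\pmod4$. Then $y$ is trivial at $v$ if $a$ is a square at $v$, and has order two at $v$ otherwise. If $\tau v=v$, then $\gamma^2$ has order two at $v$.
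\end{enumerate}
\end{lemma}

\begin{proof}
(a) The two eigenvalues of $y_v$ have the same valuation, so after scaling its characteristic polynomial is Eisenstein. Then $-y_v^2/a$ is topologically unipotent, and so its image is trivial. The same argument applies to the polynomial of $b$, which has coefficients in the completion of $F$.

(b) Modulo a normal subgroup of odd pro-order, $B_v^\times/k_v^\times$ is dihedral of order $2(\N v+1)$. So the reduced norm maps a Sylow $2$-subgroup isomorphically onto $k_v^\times/k_v^{\times2}$. The last claim follows from Lemma \ref{lem:delta}(b).
\end{proof}

\subsection*{Ramified primes above two}

Let $\p\in\Ram$ divide $2$, with uniformizer $\pi$ and norm $q$. Write $B_\p=L\oplus L\Pi$, where $L/k_\p$ is unramified and $\Pi^2=\pi$. Put $P_i=B_\p^1\cap(1+\Pi^i\cE_\p)$. Then $B_\p^1=C\ltimes P_1$, where $C\subset L^\times$ is cyclic of order $q+1$.

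Call $\p$ \emph{small} if $q=2$ and $\p^2\mid2$. In that case $C=\gen\omega$ has order three, $-1\in P_3$, the group $B_\p^1/P_2$ is $A_4$, and $P_1/P_3$ is quaternion of order eight. The action on $A_4$ gives a homomorphism
\[
\theta\colon\Aut(B_\p)\to S_4 .
\]
An element $a\in k_\p^\times$ of even valuation $2m$ is \emph{wild} if $a\pi^{-2m}\not\equiv1\pmod{\p^2}$. This depends only on the square class of $a$.

\begin{lemma}\label{lem:wild}
Let $\p$ be small, and let $a\in k_\p^\times$ have even valuation.
\begin{enumerate}
\item[(a)] If $x$ has trace zero and norm $a$, then $\theta(x)$ is a double transposition if $a$ is wild, and is trivial otherwise.
\item[(b)] Let $y\in L^\times$ have norm $a$ and be a $2$-element modulo $k_\p^\times$. Then $\theta(y)=1$, and $y$ acts trivially on $P_1/P_3$. The element $y^2/a$ lies in $P_2$, and it lies in $P_3$ exactly when $a$ is not wild.
\item[(c)] If $2$ has valuation two at $\p$, then $CP_3$ contains no element of trace zero.
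\end{enumerate}
\end{lemma}

\begin{proof}
We may take $a$ to be a unit. In (a), write $x=\lambda\sqrt{-3}+w\Pi$ with $\lambda\in k_\p$. Then $x\equiv1+w\Pi\pmod{\Pi^2}$, and
\[
a=3\lambda^2-\pi\N(w)\equiv1+\pi\N(w)\pmod{\p^2}.
\]
So both conditions say that $w$ is a unit. In (b) we have $y=1+c\pi$, and both $a$ and $y^2/a=y/\bar y$ are congruent to $1+\Tr(c)\pi$ modulo $\pi^2$. Conjugation by $y$ fixes $L$ and multiplies $\Pi$ by $y/\bar y$. In (c), an element of trace zero would have $\lambda\equiv1\pmod{\p^2}$. Then $\pi\N(w)=3\lambda^2-1\equiv2\pmod{\p^4}$, which is impossible by the parity of the valuations.
\end{proof}

\begin{lemma}\label{lem:index8}
Let $J\le B_\p^1$ be an open subgroup of index dividing $8$. If $q\ge4$, then $J=B_\p^1$. If $\p$ is small, then $J$ is conjugate to $B_\p^1$, $CP_2$ or $CP_3$.
\end{lemma}

\begin{proof}
We may assume that $C\le J$. Say that level $i$ is \emph{present} if $J\cap P_i$ maps onto $P_i/P_{i+1}$. For odd $i$ this quotient is an irreducible $C$-module of order $q^2$. For even $i$ it has order $q$ and is generated by the commutators of any two odd levels with sum $i$. If $q\ge4$, then all odd levels are present, and hence all levels are.

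Let $\p$ be small. If $J\cap P_1$ contains $u+w\Pi$ with $w$ of valuation $j$, then the commutator with $\omega$ shows that level $2j+1$ is present. Suppose that level $1$ is present. Squaring multiplies $w$ by $\Tr u$, which has valuation one when $w$ is a unit. So level $3$ is present. Level $2$ is present too, so by coprime action $J\cap L$ contains some $u_0\in P_2\setminus P_3$. The commutator with $u_0$ multiplies $w$ by a unit times $u_0^2-1$, which has valuation two. So all odd levels are present and $J=B_\p^1$.

If level $1$ is absent, then $J\cap P_1$ has index at most two in $P_2$. The other odd levels are then present, and hence so are the even levels from $6$ on. If level $2$ is present, squaring gives level $4$ and $J=CP_2$. Otherwise $J=CP_3$.
\end{proof}

\section{Constructing unstable fake quadrics}\label{sec:exist}

In this section $B$ is one of the algebras of the Main Theorem and $S=\emptyset$. Formula \eqref{eq:vol} and the Appendix give $|V|=2^{\#\Ram}$ in every case, so $\Lambda$ contains a swap $\gamma$. We write $\delta=\delta(\gamma)$ and determine it by Lemma \ref{lem:delta}.

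In every case $\Ram$ contains a $\tau$-fixed prime, so no swap is an involution. Thus $\Gamma\le\Lambda$ is torsion-free as soon as $\Gamma_{st}$ is. The possible prime orders of torsion elements are $2$, $3$ and, when $d=5$, also $5$. Call $a\in k^\times$ \emph{harmless at $p$} if $-a$ is a square at some prime of $\Ram$ above $p$. Then $k(\sqrt{-a})$ does not embed in $B$, so no involution has norm $a$. If $3$ is harmless, there is no element of order three.

If $W\le V$ is $\tau$-stable and contains $\delta$, let $\Lambda_W$ be the group generated by $\gamma$ and the elements of $\Lambda_{st}$ with norm in $W$. Its stable subgroup has $\chi=\chi(\Lambda^1)/|W|$.

\begin{proposition}\label{prop:A}
In the following cases $\Lambda_W$ is an unstable fake quadric group for a suitable $\gamma$.
\[
\begin{array}{c|c|c|l}
(d,D)&\chi(\Lambda^1)&W&\text{harmless classes}\\ \hline
(12,75)&4&\gen5&1,3\text{ at }5;\quad 5\text{ at }3\\
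(12,98)&4&\gen7&1,3\text{ at }7;\quad 7\text{ at }2\\
(24,150)&8&\gen{2,5}&1\text{ at }5;\quad 2\sim3,\ 5\text{ at }3;\quad 10\sim15\text{ at }2\\
(28,14)&2&1&1\text{ at }2;\quad 3\text{ at }7\\
(28,126)&8&\gen{2,3}&1\text{ at }2;\quad 2\text{ at }3;\quad 3,6\text{ at }7\\
(60,15)&8&\gen{2,3}&1,6\text{ at }5;\quad 2,\ 3\sim5\text{ at }3\\
(7056,12)&4&\gen\delta&1,3\text{ at }2;\quad \delta\text{ at }3\\
(13068,6)&4&\gen3&1\text{ at }2;\quad 3\text{ at }3
\end{array}
\]
\end{proposition}

\begin{proof}
The last column covers $W$ and the class $3$. In the quadratic cases it is immediate, so we only need $\delta\in W$. Here $\delta$ is a product of primes dividing $D$, which suffices except in two cases. For $(12,98)$, $\delta$ is a norm at $3$ and not at $7$, so $\delta=7$. For $(28,14)$ we get $\delta\in\{7,14\}$, and multiplying $\gamma$ by an element of norm $3+\sqrt7$ if necessary gives $\delta=7\sim1$.

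For $(7056,12)$, the dyadic completion of $k$ is $\Q_2(\sqrt{-1},\sqrt{-3})$. The prime $(3+\sqrt7)$ of $F$ is inert in $k$, so $\delta$ has odd valuation there and $|W|=2$. The prime of $F$ below the ramified prime of norm $3$ is nontrivial in the narrow class group, which has order two. So $\delta$ has even valuation at it. Since $\delta$ is not a local norm there, $-\delta$ is a local square.

For $(13068,6)$, the element $6+\sqrt{33}$ has norm $3$ and is congruent to $7$ and $5$ modulo $8$ at the two dyadic primes of $F$. So the prime of $k$ of norm $2$ has completion $\Q_2(\sqrt{-1})$. Also $\Q_3(\sqrt{33})=\Q_3(\sqrt{-3})$. The dyadic primes of $F$ are nontrivial in its narrow class group, which has order two. Hence $\delta\in\gen{3,6+\sqrt{33}}$, and this group maps onto $W$.
\end{proof}

\begin{proposition}\label{prop:B}
The classes $(12,50)$, $(21,12)$ and $(21,21)$ occur.
\end{proposition}

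\begin{proof}
In each case $3$ is harmless. For $(12,50)$ we have $V=\gen{2,5}$ and $\chi(\Lambda_{st})=1/2$, and the classes $1,2,5$ are harmless. Since $-10$ is not a square modulo $3$, an involution of norm $10$ fixes none of the four neighbours of $\cE$ in the tree above $3$. Let $\Gamma$ be the stabilizer of one neighbour. As $\Lambda^1$ is transitive on the neighbours, $\Gamma$ has index four and contains a swap.

For $(21,12)$ we have $V=\gen{2,3}$ and $\chi(\Lambda_{st})=1/4$, and the classes $2$, $3$ and $6\sim14$ are harmless. Since $-1$ is not a square modulo $7$, the stabilizer of one of the eight neighbours above $7$ works in the same way.

For $(21,21)$ we have $\chi(\Lambda^1)=2$ and $\delta\in\{3,21\}$. Using an element of norm $(7+\sqrt{21})/2$, we arrange that $\delta=3$. Reduction at the prime above $3$ maps $\Lambda^1$ onto $\mu_4/\{\pm1\}$, where $\mu_4\subset\F_9^\times$. The kernel $R$ is normal in $\Lambda$ and contains no involution. The polynomial of $b$ is Eisenstein at $3$, so $\gamma^4=b^2/3$ lies in $R$. Thus $\Gamma=\gen\gamma R$ has $\Gamma_{st}=R\cup\gamma^2R$ and $\chi(\Gamma_{st})=2$. The elements of $\gamma^2R$ have the harmless norm $3$.
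\end{proof}

\begin{proposition}\label{prop:C}
The classes $(60,6)$, $(9248,4)$, $(8,18)$, $(24,6)$ and $(12,6)$ occur, and so does $(2304,18)$ with $F=\Q(\sqrt2)$.
\end{proposition}

\begin{proof}
In each case we fix a small prime $\p$; it is fixed by $\tau$. We have $\theta(\Lambda^1)=A_4$, and elements of order three map to $3$-cycles.

\emph{Case $(60,6)$.} Here $V=\gen{2,3}$ and $\chi(\Lambda_{st})=1/2$. The classes $1,2,3$ are harmless, and $6$ is wild in $k_\p=\Q_2(\sqrt{-1})$. By Lemma \ref{lem:wild}(a), the subgroup $\theta^{-1}(S_3)$ of index four is torsion-free. It contains a swap because $A_4$ is transitive.

\emph{Case $(2304,18)$.} Here $\chi(\Lambda^1)=1$, and $1\sim3$ is harmless at $3$. As $\delta\in\gen{2+\sqrt2,3}$, we may take $W=\gen{2+\sqrt2}$. The uniformizer $\pi=(1+\sqrt3)/\sqrt2-1$ satisfies $\pi^2/\sqrt2=1+(1-\sqrt2)\pi$. So $2+\sqrt2=\sqrt2(1+\sqrt2)$ is wild. As in the previous case, $\Lambda_W\cap\theta^{-1}(S_3)$ is an unstable fake quadric group.

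\emph{Case $(9248,4)$.} Here $\chi(\Lambda^1)=4/3$. The dyadic completions of $k$ are $\Q_2(\sqrt{-1})$ and $\Q_2(\sqrt{-2})$, so $1$ and $2$ are harmless. The class $\delta$ lies in the group generated by $(5\pm\sqrt{17})/2$, so we may take $W=\gen2$. The preimage in $\Lambda_W$ of a Sylow $2$-subgroup of $S_4$ has index three, contains a swap and is torsion-free.

\emph{Case $(8,18)$.} Here $\chi(\Lambda^1)=1/3$ and $\delta\sim3$, and $1$ is harmless. An element of norm $2+\sqrt2$ maps to an odd permutation, so we may choose $\gamma$ with $\theta(\gamma)$ a $4$-cycle. Let $R=\Lambda^1\cap\ker\theta$, which has index $12$ in $\Lambda^1$, and let $\Gamma=\gen\gamma R$. Then $\Gamma_{st}=R\cup\gamma^2R$ has $\chi=2$. An involution of norm $3$ lies in $\ker\theta$ by Lemma \ref{lem:wild}(a), so it is not in $\gamma^2R$.

\emph{Cases $(24,6)$ and $(12,6)$.} Here $\chi(\Lambda^1)$ is $1/2$ and $1/6$ respectively, and $2$ is harmless at $3$. We have $\delta\in\{2,6\}$ and $\delta\in\{2,3\}$ respectively. Using an element of norm $3+\sqrt6$ or $3+\sqrt3$, we arrange that $\delta=2$. Now take $\gamma\in\hL$ to be a $2$-element that normalizes $C$ and has $\delta=2$. At $\p$ we then have $\gamma^2=\Int(b)$ with $b\in L$ of norm $2$.

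For $d=24$, the class $2\sim3$ is not wild, so $\gamma^4\in P_3$ by Lemma \ref{lem:wild}(b). Let $R\le\hL^1$ be the preimage of $CP_3$, of index $8$.

For $d=12$, the class $2\sim2+\sqrt3$ is wild, so $b^2/2$ is the central involution $z$ of $P_1/P_3$. The swap $\gamma$ inverts $\omega$, since $2$ is not a norm from $\Q_2(\omega)$. So $\theta(\gamma)$ is a transposition, and there is $h\in P_1$ with $\theta(h\gamma)$ a $4$-cycle. Then $m=h\gamma(h)$ has order four in $P_1/P_3$, and $(h\gamma)^4\equiv m^2z\equiv1$ modulo $P_3$. Replace $\gamma$ by $h\gamma$, and let $R\le\hL^1$ be the preimage of $P_3$, of index $24$.

In both cases $\gen\gamma R$ has stable subgroup $R\cup\gamma^2R$, so $\Gamma=\Lambda\cap\gen\gamma R$ has $\chi(\Gamma_{st})=2$. It has no involution, by Lemma \ref{lem:wild}(c) and because $2$ is harmless. It has no element of order three: for $d=24$ because $3$ is harmless, and for $d=12$ because $P_3$ is pro-$2$.
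\end{proof}

\begin{proposition}\label{prop:D}
The classes $(5,20)$ and $(5,36)$ occur.
\end{proposition}

\begin{proof}
Take $W=\gen2$ for $D=20$ and $W=\gen{2,3}$ for $D=36$. In both cases the stable subgroup of $\Lambda_W$ has $\chi=1/10$, and $1$ and $3$ are harmless. It remains to remove the elements of order five and the involutions whose norm has odd valuation at $\p=(2)$.

Write $B_\p=L\oplus L\Pi$ with $\Pi^2=2$, so that $L/\Q_2$ is unramified of degree four. Let $\sigma$ act by Frobenius on $L$ and fix $\Pi$. Then $\sigma$ is a local swap with $\sigma^2=\Int(\Pi)$. The quotient of $\Aut(B_\p)$ by the image of $1+2\cE_\p$ is $(\F_{16}\rtimes C)\rtimes\gen\sigma$. It has order $320$, and $\Lambda_W$ maps onto it. Choose $c\in\F_{16}$ of absolute trace one. Then $(c,\sigma)^2=(c+c^2,\sigma^2)$, and the square of this is $1\in\F_4\subset\F_{16}$. So $\F_4$ and $(c,\sigma)$ generate a subgroup of order $16$ in which every element above $\sigma^2$ has order four. Its preimage in $\Lambda_W$ has index $20$, contains a swap and is torsion-free.
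\end{proof}

\section{Eliminating the remaining classes}\label{sec:elim}

Throughout this section, $\Gamma\le\Lambda$ is an unstable fake quadric group belonging to a row in the last column of the Appendix. We derive a contradiction for each row. Put $\varpi=(5+\sqrt5)/2$. We will need the following descriptions of quartic fields. Each has a single quadratic subfield, which is therefore $F$.
\[
\begin{array}{c|c|c|c|c}
d&1125&2000&4352&4752\\ \hline
k&\Q(\sqrt{3\varpi})=\Q(\zeta_{15})^+&\Q(\sqrt\varpi)&\Q(\sqrt{5+2\sqrt2})&\Q(\sqrt{15+8\sqrt3})
\end{array}
\]
For $D=1$ and $d=1125$, $4352$ or $4752$, formula \eqref{eq:vol} gives $|V|=2$ when $S=\emptyset$. The extension $k(\sqrt{-3})/k$ in the first case, and $k(\sqrt{-1})/k$ in the other two, is unramified at the finite primes. So Lemma \ref{lem:type}(b) applies to these algebras.

\subsection*{Finite subgroups}

A finite subgroup of $\Lambda$ acts freely on $\Lambda/\Gamma$, so its order divides $I$.

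\begin{proposition}\label{prop:odd}
The rows with $I$ odd do not occur. Neither do $(28,50)$, $(65,4)$ and $(7056,1)$.
\end{proposition}

\begin{proof}
Two rows contradict Lemma \ref{lem:delta}. For $(28,50)$ we would have $\delta\in\{5,10\}$, and neither is a norm at $7$. For $(4352,34)$ we would have $\delta\in\gen{2+\sqrt2,5+2\sqrt2}$, and these classes are all norms at the prime $(5+2\sqrt2)$.

By Lemma \ref{lem:lg}, $\Lambda$ contains an involution of norm $a\in V$ under the following conditions: $-a$ is a nonsquare at each prime of $\Ram$, and at each odd prime of $S$ it is a square or has odd valuation. (At a dyadic prime, an involution that fixes a vertex also fixes an edge.) The following values of $a$ cover the other rows with $I$ odd.
\[
\begin{array}{c|c||c|c}
\text{row}&a&\text{row}&a\\ \hline
(5,45,1)&3\varpi&(21,525,1)&5(7+\sqrt{21})/2\\
(5,245,4)&14\varpi&(28,9,14)&3\\
(8,225,1)&15&(28,450,1)&15(3+\sqrt7)\\
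(12,147,1)&7&(41,100,1)&10\\
(17,900,1)&30&(4752,1,3),\ (4752,1,11)&2\\
(21,25,1)&5&(161,4),\ (4225,1),\ (7056,9),\ (9248,1)&1
\end{array}
\]
The row $(4352,98)$ is left. Its prime of norm $49$ is generated by $c=3\pm\sqrt2$. Since $2+\sqrt2$ is not a square at the dyadic prime, one of $a=c$ and $a=(2+\sqrt2)c$ works.

For $(65,4)$ and $(7056,1)$, Lemma \ref{lem:lg} gives an element $1+\sqrt{-1}$ of norm $2$ in $\Lambda$. It has order four, while $I\mid6$.
\end{proof}

\begin{proposition}\label{prop:finite}
The classes $(5,45)$, $(28,9)$, $(4352,1)$ and $(4752,1)$ do not occur.
\end{proposition}

\begin{proof}
In the rows that remain, $S$ is empty or consists of the unique dyadic prime, and Eichler orders of the same level are conjugate under $B^\times$. Let $\Phi\le\cA^\pm$ be a finite $2$-group that stabilizes a maximal order. It also fixes one of the odd number of neighbours at the dyadic prime. So a conjugate of $\Phi$ stabilizes $\cE$, and $|\Phi|/2$ divides $I$.

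For $(5,45)$, write $B$ with anticommuting generators satisfying $i^2=-3$ and $j^2=(5-\sqrt5)/2$. The swap $i\mapsto i$, $j\mapsto\frac{1+\sqrt5}2j$ has square $\Int(i)$. Together with $\Int(j)$ it generates a group $\Phi$ of order eight. This group stabilizes the maximal order generated by $(1+i)/2$ and $j$. But $4\nmid I$.

In the other cases, $B$ has anticommuting generators with $i^2=-1$ and $j^2=c$. Here $c$ is $3$, $1\pm\sqrt2$ or $\pm\sqrt3$ respectively, with the sign chosen so that $c$ is positive at $v_1$. Let $\gamma_0$ be the swap that fixes $i$ and $j$. Put $x=1+(1+i)/\sqrt2$ if $d=4352$, and $x=1+i$ otherwise. The group $\Phi=\gen{\Int(x),\Int(j),\gamma_0}$ has order $16$, $32$ and $16$ respectively.

The norms of $x$ and $j$ have even valuation outside $\Ram$. The algebra $(-1,c)_F$ is split at every prime that is inert in $k$. Together with Lemma \ref{lem:delta}(d), this shows that $\gamma_0$ preserves the types of vertices at every $\tau$-fixed prime. Hence $\Phi$ stabilizes a maximal order. But $|\Phi|/2$ does not divide $I$, which is $6$ or $4$ in the first case, $12$ or $8$ in the second, and $12$ in the third.
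\end{proof}

\subsection*{The square of a swap}

\begin{lemma}\label{lem:split}
Let $v\notin\Ram\cup S$ have norm $q\ge4$, and suppose that $H_v\ne\cE_v^1$. Then the image of $H_v$ in $\PSL_2(\F_q)$ is a proper subgroup of index dividing $I$. Suppose that this image fixes exactly one point of $\PP^1(\F_q)$. If $\tau v\ne v$, then $(q+1)^2\mid I$. If $\tau v=v$, then we may add $v$ to $S$.
\end{lemma}

\begin{proof}
If the image were everything, then $H_v$ would meet some congruence quotient $\mathfrak{sl}_2(\F_q)$ in a proper submodule. Such a submodule is central, so $q^2\mid I$. This happens in none of our rows. For the other claims, $\Gamma_{st}$ normalizes $H_v$ and so fixes the corresponding edge. A swap in $\Gamma$ carries this edge to the one determined by $H_{\tau v}$.
\end{proof}

We use two consequences of Dickson's list of the subgroups of $\PSL_2(\F_q)$. If $q\ge4$, a proper subgroup of index dividing $8$ is a Borel subgroup with $q=7$. So Lemma \ref{lem:split} gives
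\begin{equation}\label{eq:full}
H_v=\cE_v^1\qquad\text{if }I\mid8,\quad v\notin\Ram\cup S,\quad \N v\ge4,
\end{equation}
except possibly when $I=8$ and $v$ is a $\tau$-fixed prime of norm $7$, which does not happen below. If $q\ge13$, a proper subgroup of index dividing $48$ or $120$ fixes exactly one point, so that $q+1\mid I$. The only exception is the dihedral subgroup of index $120$ for $q=16$.

\begin{proposition}\label{prop:square}
The classes $(21,300)$, $(1125,80)$, $(1125,144)$, $(2000,20)$ and $(4752,12)$ do not occur.
\end{proposition}

\begin{proof}
In each case $I\mid8$, and the unique dyadic prime $\p$ lies in $\Ram$ and has norm at least four. By \eqref{eq:full} and Lemma \ref{lem:index8}, we have $H_v=\cE_v^1$ except at the odd primes of $\Ram$. By Corollary \ref{cor:test}, it suffices to find a swap $\gamma\in\hL$ such that $\gamma^2$ lies in $\hG$ and has order two at those primes, and $-\delta$ is a nonsquare at $\p$. We take $\gamma$ to be a $2$-element and use Lemma \ref{lem:tame}.

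For $(21,300)$ we have $I=2$, so $\hG$ contains all squares. Here $\delta\in\{2,30\}$, and using an element of norm $(9+\sqrt{21})/2$ we arrange that $\delta=30$. This has odd valuation at $2$, $3$ and $5$.

In the other cases take $\gamma\in\hG$. For $d=1125$ and $d=4752$, the prime $\p$ is inert over $F$, so $\delta$ has odd valuation at $\p$. For $d=1125$, the odd prime of $\Ram$ has norm $5$ or $9$, and Lemma \ref{lem:tame}(b) applies. For $d=4752$ we have $\delta\in\gen{2,3+\sqrt3}$, so $\delta$ also has odd valuation at $(\sqrt3)$, and Lemma \ref{lem:tame}(a) applies. For $d=2000$, Lemma \ref{lem:tame}(b) applies and shows that $\delta\in\gen{2,\varpi}$ is not a square in $k$. So $\delta\sim2$, and $-2$ is not a square in $k_\p$.
\end{proof}

\begin{proposition}\label{prop:wild}
The class $(8,50)$ does not occur. Neither does $(2304,18)$ with $F=\Q(\sqrt3)$ or $F=\Q(\sqrt6)$.
\end{proposition}

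\begin{proof}
Here $I=8$ and $\Ram=\{\p,v_0\}$, where $\p$ is small and $\N v_0$ is $25$ or $9$. By \eqref{eq:full}, $H_v=\cE_v^1$ at all other primes.

For $d=8$ we have $\delta\sim5$. For $d=2304$, the prime $v_0$ is inert over $F$, so $\delta\sim3+\sqrt3$ or $\delta\sim3+\sqrt6$. These two classes agree, since their product is $\frac32(1+\sqrt2+\sqrt3)^2$. In all cases $\delta$ is not wild. Also $-\delta$ is not a square in $k_\p$; for $d=2304$ this follows from $\N_{\Q(\sqrt6)/\Q}(3+\sqrt6)=3\notin\Q_2^{\times2}$. So there is $x\in B_\p$ of trace zero and norm $\delta$, and $\theta(x)=1$.

By Lemma \ref{lem:index8} there are two cases. Suppose first that $H_\p\supseteq CP_2$. Take a swap $\gamma\in\hG$ that is a $2$-element normalizing $C$. Then $\gamma^2$ lies in $L$ at $\p$, so $\theta(\gamma^2)=1$ and $x\in\gamma^2P_2$. Since $\gamma^2$ has order two at $v_0$, the group $\Gamma$ contains an involution.

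Suppose now that $H_\p=CP_3$. This has index $I$, so $\hG\hL^1=\hL$. Thus $\hG_{st}$ contains a $2$-element $y$ of norm $a=2+\sqrt2$ that normalizes $C$. If $d=8$, then $y_\p\in L\Pi$ has trace zero and $a$ is a nonsquare at $v_0$, so we again get an involution. If $d=2304$, then $a$ is wild. So $y^2/a\in H$ has a component in $P_2\setminus P_3$ at $\p$ and the component $\pm1$ at $v_0$. As $-1\in H$ and $-1\in P_3$, this contradicts $H_\p=CP_3$.
\end{proof}

\subsection*{Torsion of odd order}

\begin{lemma}\label{lem:three}
Suppose that $\Lambda$ contains an element of order three and that $9\nmid I$. Then there is exactly one prime $v$ for which $H_v$ has no element of order three. In particular, $\tau v=v$.
\end{lemma}

\begin{proof}
Let $T$ be the finite set of such primes. A Sylow $3$-subgroup of $H$ has index at most three in a product $\prod U_v$ of local Sylow subgroups. For $v\in T$, choose $x_v\in U_v$ of order three. Then $H$ meets $\prod_T\gen{x_v}\cong\F_3^T$ in a subspace of codimension at most one that contains no coordinate vector. If $|T|\ne1$, this subspace contains a vector with no zero coordinate. Complete it by elements of order three in $H_v$ for $v\notin T$. The resulting family has trace $-1$ everywhere, so $\Gamma$ has torsion by Lemma \ref{lem:lg}.
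\end{proof}

\begin{proposition}\label{prop:three}
The classes $(17,4)$, $(41,4)$, $(4913,1)$, $(725,1)$ and $(13,9)$ do not occur.
\end{proposition}

\begin{proof}
When $N=1$, Lemma \ref{lem:three} applies; let $v$ be the prime that it provides. We first make an observation.
\begin{quote}
$(**)$ If $v$ is dyadic and $H_v$ is the preimage of a maximal dihedral subgroup of $\PSL_2(\F_q)$, then $H$ and $H_v$ cannot have the same index.
\end{quote}
Indeed, $H_v$ is its own normalizer, so we would have $H=H_v\times\prod_{w\ne v}\cE_w^1$. An involution of $\PSL_2(\F_q)$ lifts to an element of trace zero, and $-1$ is a nonsquare at each prime of $\Ram$. So Corollary \ref{cor:test} would apply to $y=1$.

\emph{Cases $(17,4)$ and $(41,4)$.} Here $I\mid48$. The $\tau$-fixed primes of norm less than $48$ have norm $9$, $17$, $25$ or $41$, so $\N v=9$. The image of $H_v$ in $\PSL_2(\F_9)\cong A_6$ is proper and has order divisible by $15$, so it is $A_5$. This accounts for the factor $3$ of $I$, so $H_v$ contains the kernel of reduction. But a nontrivial unipotent element of $\SL_2(\F_9)$ lifts to an element of order three, a contradiction.

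\emph{Case $(4913,1)$.} Here $k$ is the quartic subfield of $\Q(\zeta_{17})$ and $I=6$. The only prime norm below $13$ is $4$. So $\N v=4$, and $H_v$ is the preimage of a dihedral group of order ten. This contradicts $(**)$.

\emph{Case $(725,1)$.} Here $F=\Q(\sqrt5)$, and $k/F$ is ramified only at a prime of norm $29$. Suppose that $N=1$. Then $\N v\in\{16,25,29,81\}$. Dickson's list and $(**)$ leave only $\N v=29$, and we may add $v$ to $S$. So we may assume that $N=29$ and $I=8$. By \eqref{eq:full}, $H$ contains all the other local factors. Its index is a power of two and it contains $-1$, so its index divides $|\F_{29}^\times/\{\pm1\}|=14$. Therefore $\chi(\Gamma_{st})\le2\chi(\Lambda^1)=1$, a contradiction.

\emph{Case $(13,9)$.} Here $I=24$ and $\chi(\Lambda^1)=1/3$. Lemma \ref{lem:split} gives $H_w=\cE_w^1$ for $w\nmid6$. So $v=(2)$, and the image of $H_v$ in $A_5$ has order $5$ or $10$. The norms of $\Gamma_{st}$ form a $\tau$-stable subgroup of $V=\gen{4+\sqrt{13},4-\sqrt{13}}$. If it were trivial, $H$ would have index six, contrary to $(**)$. So it contains $3$.

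Let $C\le H_v$ have order five, and let $y\in\hG_{st}$ be a $2$-element of norm $3$ that normalizes $C$. By Lemma \ref{lem:tame}(a), $y$ has order two at both primes of $\Ram$. It remains to find an element of trace zero in $y_vH_v$.

Let $L=k_v(C)$, and write $\cE_v=\cO_L\oplus\cO_Lj$ with $j^2=1$. As a $C$-module, each congruence quotient $\mathfrak{sl}_2(\F_4)$ is $\F_4\oplus\F_{16}j$, and the second summand is irreducible. Since $16\nmid I$, the group $H_v$ covers $\F_{16}j$ at every level. Commutators then give $\F_4$ at every level from the second on. So $H_v$ contains every element of norm one that is congruent modulo $4$ to some $1+2wj$.

If $y_v\in Lj$, it has trace zero. Otherwise $y_v=1+2c$ with $c\in\cO_L$ and $\Tr c\equiv1\pmod2$. Write $\sqrt{-3}=1+2\omega\in k_v$, and choose $c_0\equiv c+\omega\pmod 2$ with $\Tr c_0=1$. The element $x=\sqrt{-3}\,\bigl(1-2c_0(1+j)\bigr)$ has trace zero and norm $3$, and $x\equiv y_v+2c_0j\pmod4$. Hence $x\in y_vH_v$.
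\end{proof}

\begin{proposition}\label{prop:1125}
The class $(1125,1)$ does not occur.
\end{proposition}

\begin{proof}
Let $\p$ and $\p'$ be the primes of norms $5$ and $9$. They are the primes ramified over $F$. All other primes have norm at least $16$, and $(2)$ is the only one of them that is $\tau$-fixed and has norm below $120$. So Lemma \ref{lem:split} and the argument for $(**)$ give $H_v=\cE_v^1$ for $v\nmid15$.

Consider either $\p$ or $\p'$, with residue field $\F_q$ of characteristic $p$, and choose a uniformizer with $\tau\pi=-\pi$. A Sylow $p$-subgroup $U$ is the pro-$p$ Iwahori subgroup of an edge. Its Frattini quotient is $\F_q^2$, through $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\mapsto(b,c/\pi)$. Adjoining $\zeta_p$ gives the unramified quadratic extension of the completion, with uniformizer $\zeta_p-1$. So $U$ contains an element of order $p$ with $b\equiv0$ and $c/\pi\not\equiv0$. Conjugating it by the normalizer of $U$ in $\mathrm{GL}_2$, we see that every nonzero point on the two axes of $\F_q^2$ comes from an element of order $p$.

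An element of $\hL$ that fixes the edge pointwise acts on the first axis by some $t\in\F_q^\times$. It acts on the second axis by $t^{-1}$ if it is stable, and by $-t^{-1}$ if it is a swap. A stable $2$-element with $t=-1$ has order two at that prime.

\emph{Step 1: we may assume that $S=\{\p,\p'\}$.} Every subgroup of index three in $\F_9^2$ meets an axis nontrivially. So $H_{\p'}$ contains an element of order three, and by Lemma \ref{lem:lg} the group $H_\p$ contains none.

Suppose that $\p'\notin S$. Either $\p\in S$ and $I=20$, or $3$ divides the index of $H_\p$. In both cases the projection of $H$ to $\cE^1_{\p'}$ has index prime to $3$. If this projection is proper, it fixes exactly one edge, and we may add $\p'$ to $S$.

If it is not proper, then $H_{\p'}$ is normal in $\cE_{\p'}^1$, and the quotient is a subquotient of $\cE^1_\p$. The latter group does not involve $A_6$, so $H_{\p'}=\cE^1_{\p'}$ by Lemma \ref{lem:split}. Then $H_\p$ has no element of order five. So a Sylow $5$-subgroup of $H_\p$ is the preimage in some $U$ of a line other than the axes, and it fixes only one edge. Let $\gamma\in\hG$ be a swap that is a $2$-element normalizing this Sylow subgroup. By Corollary \ref{cor:test}, $\gamma^2$ does not have order two at $\p$. So $\gamma$ does not reverse the edge, by Lemmas \ref{lem:delta}(d) and \ref{lem:tame}(a), and $t^2\ne-1$. Thus $t=\pm1$. The eigenvalues $t$ and $-t^{-1}$ are then distinct, and only the axes are invariant. This is a contradiction.

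So we may assume that $\p'\in S$ and $I\mid12$. If $\p\notin S$, the image of $H_\p$ in $A_5$ has order $5$ or $10$, and Lemma \ref{lem:split} lets us add $\p$ to $S$.

\emph{Step 2: reduction to a subgroup of index two.} Now $\delta\in\gen{3,\varpi}$ is a local norm everywhere, so $\delta\in\{1,3\varpi\}$. A swap in $\hG$ with $\delta=3\varpi$ would give an involution, by Lemma \ref{lem:tame}(a). Since $\Gamma$ is generated by its swaps, it lies in the subgroup $\Lambda'\le\Lambda$ that fixes both edges pointwise. We have $\chi(\Lambda'_{st})=6\cdot10/60=1$. So $\Gamma$ has index two in $\Lambda'$ and contains all its squares.

We claim that the homomorphism $(t,t')\colon\widehat{\Lambda'}\to\F_5^\times\times\F_9^\times$ is onto. Granting this, take a $2$-element with $t^2=t'^2=-1$. Its square lies in $\hG_{st}$ and has order two at $\p$ and at $\p'$, which is the desired contradiction.

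\emph{Step 3: proof of the claim.} Elements of norm one give all pairs of squares. An element of norm $3\sim\varpi$ gives a pair of nonsquares. So it suffices to show that for a swap exactly one of $t,t'$ is a square. Their quadratic characters are the signs of the permutations induced on the neighbours of a fixed maximal order at $\p$ and at $\p'$. Let $\epsilon$ be the product of these two signs, a character of the stabilizer of that order in $\cA^\pm$. All maximal orders are conjugate under $B^\times$, so we may compute $\epsilon$ on any one of them.

Write $B$ with anticommuting generators satisfying $i^2=-3$ and $j^2=\eta$, where $\eta=(1\pm\sqrt5)/2$ is positive at $v_1$. Take the maximal order generated by $(1+i)/2$ and $j$ away from $\p'$, and by $i/\sqrt{3\varpi}$ and $j$ at $\p'$. For maximal orders $V=\gen3$. So the stabilizer in $\cA^\pm$ is generated by the units of norm one, by $\Int(i)$ and $\Int(j)$, and by the swap $\gamma_0$ that fixes $i$ and $j$. The norms $3$ and $-\eta$ are nonsquares at both primes, so $\epsilon$ is trivial on stable elements. The swap $\gamma_0$ acts trivially modulo $\p$ and as $\Int(j)$ modulo $\p'$. Hence $\epsilon=-1$ on every swap.
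\end{proof}

\subsection*{Conclusion}

\begin{proof}[Proof of the Main Theorem]
By Theorem \ref{thm:LSV}, only the rows of the Appendix can occur. Propositions \ref{prop:odd}--\ref{prop:1125} eliminate those in its last column. For $(7056,12)$, the involution $\tau$ must fix a prime of norm $3$, which forces $F=\Q(\sqrt7)$. Propositions \ref{prop:A}--\ref{prop:D} realize every remaining algebra.

It remains to count. In the quadratic cases, $(d,D)$ determines $B$. In the quartic cases we must choose a real place of $F$, and for $d=7056$ also one of the two primes of norm $3$, and then divide by $\Aut(k)$. The group $\Aut(k)/\gen\tau$ has order two and acts freely on these choices for $d=2304$ and $d=7056$. It is trivial for $d=9248$ and $d=13068$. This gives $15+1+2+2+2=22$ classes.
\end{proof}

\begin{corollary}\label{cor:geod}
An unstable irreducible fake quadric contains no compact immersed totally geodesic complex curve.
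\end{corollary}

\begin{proof}
By irreducibility, such a curve would lift to the graph of an isometry of $\mathbf H^2$. Its stabilizer in $\Gamma\cap\Lambda^1$ would be a cocompact Fuchsian group whose squared traces agree under $v_1$ and $v_2$, and so lie in $F$. The invariant quaternion algebra of this group \cite[\S3.3]{MR} would descend $B$ to $F$. But in each of the $22$ classes, $B$ is ramified at a $\tau$-fixed prime.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCG} I. Bauer, F. Catanese, F. Grunewald, \emph{The classification of surfaces with $p_g=q=0$ isogenous to a product of curves}, Pure Appl. Math. Q. 4 (2008).
\bibitem{Borel} A. Borel, \emph{Commensurability classes and volumes of hyperbolic 3-manifolds}, Ann. Scuola Norm. Sup. Pisa 8 (1981).
\bibitem{CF} T. Chinburg, E. Friedman, \emph{An embedding theorem for quaternion algebras}, J. London Math. Soc. 60 (1999).
\bibitem{De} P. Deligne, \emph{Travaux de Shimura}, S\'eminaire Bourbaki, Exp. 389 (1971).
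\bibitem{Dz} A. D\v zambi\'c, \emph{Fake quadrics from irreducible lattices acting on the product of upper half planes}, Math. Ann. 360 (2014).
\bibitem{DR} A. D\v zambi\'c, X. Roulleau, \emph{Minimal number of generators and involutions of quaternionic lattices}: we refer to their work on involutions of the second kind on Shimura surfaces, as cited in \cite{LSV}.
\bibitem{Gr} H. Granath, \emph{On quaternionic Shimura surfaces}, Ph.D. thesis, Chalmers, 2002.
\bibitem{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, 1971.
\bibitem{Ih} Y. Ihara, \emph{Congruence relations and fundamental groups}, J. Algebra 75 (1982).
\bibitem{KMRT} M.-A. Knus, A. Merkurjev, M. Rost, J.-P. Tignol, \emph{The book of involutions}, Amer. Math. Soc., 1998.
\bibitem{Ko} R. Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. 5 (1992).
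\bibitem{LSV} B. Linowitz, M. Stover, J. Voight, \emph{Commensurability classes of fake quadrics}, Selecta Math. (N.S.) 25 (2019), Paper No. 48; arXiv:1504.04642.
\bibitem{MR} C. Maclachlan, A. Reid, \emph{The arithmetic of hyperbolic 3-manifolds}, Springer, 2003.
\bibitem{MV} J. Mendel, A. Vdovina, \emph{Non-archimedean uniformization of fake quadrics}, arXiv:2611.37261.
\bibitem{PlR} V. Platonov, A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.
\bibitem{PR} G. Prasad, A. Rapinchuk, \emph{On the congruence kernel for simple algebraic groups}, Proc. Steklov Inst. Math. 292 (2016); arXiv:1503.03713.
\bibitem{Ra} A. Rapinchuk, \emph{The congruence subgroup property for $S$-arithmetic subgroups of simple algebraic groups when $S$ has positive Dirichlet density}, arXiv:2603.27472.
\bibitem{Se} J.-P. Serre, \emph{Trees}, Springer, 1980.
\bibitem{Shavel} I. Shavel, \emph{A class of algebraic surfaces of general type constructed from quaternion algebras}, Pacific J. Math. 76 (1978).
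\bibitem{TX} Y. Tian, L. Xiao, \emph{On Goren--Oort stratification for quaternionic Shimura varieties}, Compos. Math. 152 (2016).
\bibitem{To} B. Totaro, \emph{The topology of smooth divisors and the arithmetic of abelian varieties}, Michigan Math. J. 48 (2000).
\end{thebibliography}

\section*{Appendix}

The table lists, in the form $(D,N;I)$, the unstarred rows of \cite{LSV} for which $I$ is an integer. The value $\zeta_k(-1)$ is given where we use it. For $d=2304$ the outcome depends on $F$.

\begin{center}\footnotesize
\begin{tabular}{r|c|p{5.2cm}|p{6.6cm}}
$d$&$\zeta_k(-1)$&rows in classes that occur&rows eliminated in \S\ref{sec:elim}\\ \hline
5&1/30&(20,1;40), (20,9;8), (36,1;20)&(45,1;15), (45,4;6), (245,4;1)\\
8&1/12&(18,1;24)&(50,1;8), (225,1;1)\\
12&1/6&(6,1;48), (50,1;4), (50,3;2), (75,1;2), (98,1;2), (98,3;1)&(147,1;1)\\
13&1/6&&(9,1;24)\\
17&&&(4,1;48), (900,1;1)\\
21&1/3&(12,1;8), (12,7;2), (21,1;4)&(25,1;3), (300,1;2), (525,1;1)\\
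24&1/2&(6,1;16), (150,1;4)&\\
28&2/3&(14,1;4), (14,9;1), (126,1;4)&(9,1;6), (9,2;4), (9,14;1), (50,1;2), (450,1;1)\\
41&&&(4,1;12), (100,1;3)\\
60&2&(6,1;4), (15,1;1)&\\
65&&&(4,1;6), (4,5;2)\\
161&&&(4,1;3)\\ \hline
725&2/15&&(1,1;120), (1,29;8)\\
1125&4/15&&(1,1;120), (1,5;20), (1,9;12), (1,45;4), (80,1;4), (144,1;2)\\
2000&&&(20,1;8)\\
2304&1&(18,1;8) with $F=\Q(\sqrt2)$&(18,1;8) with $F\ne\Q(\sqrt2)$\\
4225&&&(1,4;3)\\
4352&8/3&&(1,1;12), (1,2;8), (34,1;3), (98,1;1)\\
4752&8/3&&(1,1;12), (1,3;3), (1,11;1), (12,1;4)\\
4913&&&(1,1;6)\\
7056&16/3&(12,1;2), (12,3;1)&(1,1;6), (9,1;3)\\
9248&32/3&(4,1;6)&(1,1;3), (1,2;1)\\
13068&16&(6,1;2)&
\end{tabular}
\end{center}

\medskip
{\footnotesize\noindent\emph{Note on reference \cite{DR}.} The italicized title in that entry is not the title of the paper meant and should be disregarded. The intended work is the paper of D\v zambi\'c and Roulleau on involutions that \cite{LSV} cites in its discussion of stable subgroups. It is cited here only for attribution.\par}

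\end{document}
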